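\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\conv}{\mathrm{conv}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\lattice}{\mathcal{L}}

\title{Existence and nonexistence of\\ $(d-i)$-simplicial $i$-simple $d$-polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if $i\geq 250$ and $d-i\geq 250$, then the simplex is the only $(d-i)$-simplicial $i$-simple $d$-polytope. In particular, for $i\geq 250$, every self-dual $i$-simplicial $2i$-polytope is a simplex. In this range, these results answer questions of Kalai and of Novik and Zheng in the negative. In the opposite direction, we use a doubling operation to construct infinitely many $3$-simplicial $5$-simple $8$-polytopes. This removes both exceptions from a theorem of Novik and Zheng: an infinite family of $(d-i)$-simplicial $i$-simple $d$-polytopes exists for all $2\leq i\leq d-2\leq 6$.
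\end{abstract}

\section{Introduction}
The subject of this paper is how close a polytope can come to being both simplicial and simple.

A $d$-polytope is \emph{$a$-simplicial} if its $a$-faces are simplices, and \emph{$b$-simple} if its dual is $b$-simplicial. When $a+b>d$, only the simplex has both properties; see \cite[Section 1]{PZ}. The first interesting case is therefore $a+b=d$, the case of $(d-i)$-simplicial $i$-simple $d$-polytopes. The values $i=1$ and $i=d-1$ give the simplicial and the simple polytopes, and duality exchanges $i$ with $d-i$.

For the remaining values of $i$, examples are scarce. Infinite families with $i=2$ were found by Eppstein, Kuperberg and Ziegler \cite{EKZ} for $d=4$, and by Paffenholz and Ziegler \cite{PZ} for every $d\geq4$. For $i=3$ there is the dual of the demicube in each dimension, and the Gosset--Elte polytopes \cite{Coxeter} supply a few more examples in dimensions at most $8$. Novik and Zheng \cite{NZ} introduced a merging operation and obtained infinite families for all $2\leq i\leq d-2\leq 6$ except $(i,d)=(3,8)$ and $(5,8)$. They also obtained infinite families of self-dual $i$-simplicial $2i$-polytopes for $2\leq i\leq 4$. To our knowledge, no pair $(i,d)$ has been ruled out so far. The following questions come from \cite[Problems 19.5.23 and 19.5.24]{Kalai} and \cite[Question 1.1]{NZ}.

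\begin{question}\label{q:main}\quad
\begin{enumerate}
\item Given $2\leq i\leq d-2$, is there a $(d-i)$-simplicial $i$-simple $d$-polytope other than the simplex? Are there infinitely many?
\item For which $i$ and $d$ is there a self-dual $i$-simplicial $d$-polytope other than the simplex?
\end{enumerate}
\end{question}

We show that the theorem of Novik and Zheng holds without exceptions in dimensions up to $8$, and that it cannot be extended to all pairs $(i,d)$. Our results are as follows.
\begin{enumerate}
\item If $i\geq 250$ and $d-i\geq 250$, then every $(d-i)$-simplicial $i$-simple $d$-polytope is a simplex; see Theorem \ref{thm:main}. So the answer to Question \ref{q:main}(1) is negative in every dimension for all but a bounded number of values of $i$.
\item If $i\geq 250$, then every self-dual $i$-simplicial $2i$-polytope is a simplex; see Corollary \ref{cor:selfdual}.
\item For all $2\leq i\leq d-2\leq 6$, there are infinitely many combinatorial types of $(d-i)$-simplicial $i$-simple $d$-polytopes; see Theorem \ref{thm:eight}. The new cases are $(i,d)=(3,8)$ and $(5,8)$.
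\end{enumerate}
The number $250$ is surely not optimal. When $d\geq 9$, we do not decide existence for $4\leq\min\{i,d-i\}<250$, nor the existence of infinite families for $\min\{i,d-i\}=3$. In particular, the case of $5$-simplicial $5$-simple $10$-polytopes remains open.

The proof of the first result studies the intervals of the face lattice that cross its two central ranks; we call them minors. Let $\delta$ measure how far the two-dimensional minors are, on average, from being triangles. A local argument shows that a random $m$-dimensional minor fails to be a simplex with probability at most about $2m\delta$. On the other hand, the Dehn--Sommerville relations and the nonnegativity of the $h$-numbers of an auxiliary sphere force roughly quadratic growth in $m$, as long as $m$ is small compared with $\sqrt d$. For large $d$ the two estimates are incompatible.

Using $h$-numbers to control the average size of small faces is an idea of Nikulin \cite{Nikulin}. It was applied to unavoidable faces of simple polytopes by Kalai \cite{Kalai90} and recently by De Loera, Fang, Guo, Lu and Zheng \cite{DFGLZ}. Our auxiliary sphere is one of the generalized Bier spheres of Bj\"orner, Paffenholz, Sj\"ostrand and Ziegler \cite{BPSZ}. The third result follows \cite{EKZ,PZ} in gluing copies of a symmetric polytope along facets.

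The paper is organized as follows. Section 2 collects notation and the known results that we use. Section 3 treats dimension eight and is independent of what follows it. In Section 4 we introduce minors and prove the linear bound, Theorem \ref{thm:linear}. In Section 5 we derive the nonexistence results and state two open questions.

\section{Preliminaries}
We refer to \cite{Grunbaum,Ziegler} for background on polytopes. The vertex set of a polytope $P$ is denoted by $V(P)$, its face lattice by $\lattice(P)$, and its number of $k$-faces by $f_k(P)$. We count $\emptyset$ and $P$ as faces, and we identify a simplex face with its vertex set. For faces $G\subsetneq H$, the interval $[G,H]$ is the face lattice of a polytope $H/G$ of dimension $\dim H-\dim G-1$. Every $d$-polytope satisfies $f_k(P)\geq\binom{d+1}{k+1}$.

It is convenient to use symmetric notation. A polytope $P$ has \emph{type $(a,b)$} if $\dim P=a+b$, the interval $[\emptyset,\sigma]$ is Boolean for every $a$-face $\sigma$, and the interval $[\tau,P]$ is Boolean for every $(a-1)$-face $\tau$. The last condition says that $\tau$ lies in exactly $b+1$ facets. Thus the $(d-i)$-simplicial $i$-simple $d$-polytopes are the polytopes of type $(d-i,i)$. The dual $P^*$ of a polytope of type $(a,b)$ has type $(b,a)$, and polytopes of type $(a,0)$ or $(0,b)$ are simplices.

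If $P$ has type $(a,b)$, then each $a$-face lies in exactly $b$ facets. Each $(a-1)$-face $\tau$ lies in $b+1$ faces of dimension $a$; every facet through $\tau$ misses exactly one of them, and this is a bijection between the two sets.

We use homogeneous coordinates: $\R^d$ is identified with $\R^d\times\{1\}\subset\R^{d+1}$, and a vector with positive last coordinate represents the point on its ray. For a facet $G$ of a $d$-polytope $P\subset\R^d$, we let $\varphi_G$ be a nonzero linear functional on $\R^{d+1}$ that vanishes on $G$ and is nonnegative on $P$.

Let $K$ be a simplicial complex homeomorphic to the $(d-1)$-sphere. Its \emph{$h$-numbers} are defined by
\begin{equation}\label{eq:h}
\sum_{j=0}^d h_jq^{d-j}=\sum_{\phi\in K}(q-1)^{d-|\phi|},
\end{equation}
where the sum on the right includes the empty face. They satisfy $h_j=h_{d-j}$ by \cite{Klee} and $h_j\geq0$ by \cite{Stanley}.

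Finally, let $P$ be a polytope and let $\mathcal I$ be an order ideal of $\lattice(P)$ that contains $\emptyset$ but not $P$. Order the intervals $[G,H]$ with $G\in\mathcal I$ and $H\notin\mathcal I$ by reverse inclusion, and delete the minimum $[\emptyset,P]$. By \cite[Theorem 2.2]{BPSZ}, the order complex of this poset is a subdivision of the barycentric subdivision of $\partial P$. In particular, it is a sphere of dimension $\dim P-1$.

\section{A warm-up: the missing cases in dimension eight}
The merging operation of \cite{NZ} needs a polytope with a simple vertex, and we know of no non-simplex polytope of type $(3,5)$ that has one. Instead, we reflect a polytope in a non-simplex facet.

\subsection{The doubling operation}
Throughout this subsection, $P\subset\R^d$ has type $(a,b)$ with $a,b\geq 2$.

\begin{definition}\label{def:mirror}
A \emph{mirror} of $P$ is a pair $(F,o)$, where $F$ is a facet of $P$ and $o$ is a point of $\R^d$, such that
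\begin{enumerate}
\item[(M1)] $\varphi_F(o)<0$, and $\varphi_G(o)\geq0$ for every facet $G\neq F$;
\item[(M2)] every $(a-1)$-face of $F$ lies in exactly one facet $G$ with $\varphi_G(o)>0$.
\end{enumerate}
We always scale $\varphi_F$ so that $\varphi_F(o)=-1$. Two mirrors $(F,o)$ and $(F',o')$ are \emph{opposite} if $F\cap F'=\emptyset$ and $\varphi_F(o')\varphi_{F'}(o)\geq1$.
\end{definition}

Given a mirror, let $\rho(y)=y+2\varphi_F(y)o$. This is a linear involution of $\R^{d+1}$ that fixes $F$ and satisfies $\varphi_F\circ\rho=-\varphi_F$. For $y\in P$, the vector $\rho(y)$ represents a point of the segment $[y,o]$. Hence $\rho P$ is a polytope in $\R^d$ that is projectively equivalent to $P$ and lies on the other side of $F$. We call $\widehat P=P\cup\rho P$ the \emph{double} of $P$ along $(F,o)$.

\begin{proposition}\label{prop:double}
The double $\widehat P$ is a polytope of type $(a,b)$. Its facets are the sets $G\cup\rho G$, where $\varphi_G(o)=0$, and the sets $G$ and $\rho G$, where $\varphi_G(o)>0$.
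\end{proposition}
\begin{proof}
Consider the inequalities $\varphi_G\geq0$ and $\varphi_G\circ\rho\geq0$, for all facets $G\neq F$. We have
\begin{equation}\label{eq:rho}
\varphi_G\circ\rho=\varphi_G+2\varphi_G(o)\varphi_F.
\end{equation}
So by (M1), in the half-space $\varphi_F\geq0$ these inequalities define $P$. The system is invariant under $\rho$, and hence it defines $\widehat P$. Thus $\widehat P$ is convex. By \eqref{eq:rho}, the zero set of $\varphi_G$ on $\widehat P$ is $G\cup\rho G$ if $\varphi_G(o)=0$, and is $G$ otherwise. This gives the list of facets.

Let $\Gamma$ be a face of $\widehat P$ of dimension $a-1$ or $a$. Then $\Gamma\cap P$ is a face of $P$. Up to the symmetry $\rho$, there are two cases.

Case 1: $\Gamma\subseteq P$. If $\dim\Gamma=a$, then $\Gamma$ is a simplex. Let $\dim\Gamma=a-1$. If $\Gamma\not\subseteq F$, then each of the $b+1$ facets of $P$ through $\Gamma$ yields exactly one facet of $\widehat P$ through $\Gamma$. If $\Gamma\subseteq F$, then by (M2), $F$ yields none, one facet yields two, and the other $b-1$ yield one each. Either way, $\Gamma$ lies in $b+1$ facets of $\widehat P$.

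Case 2: $\varphi_F$ takes both signs on $\Gamma$. Then $\dim(\Gamma\cap P)=\dim\Gamma$ and $\dim(\Gamma\cap F)=\dim\Gamma-1$. If a facet $G$ of $P$ contains $\Gamma\cap P$, then $G\neq F$ and $\varphi_G$ vanishes on all of $\Gamma$, so $\varphi_G(o)=0$. Thus the facets of $\widehat P$ through $\Gamma$ correspond to the facets of $P$ through $\Gamma\cap P$. If $\dim\Gamma=a-1$, there are $b+1$ of them. If $\dim\Gamma=a$, there are $b$ of them, and together with $F$ they are all the facets of $P$ through the $(a-1)$-face $\Gamma\cap F$. This contradicts (M2), so no $a$-face belongs to Case 2.
\end{proof}

\begin{corollary}\label{cor:iterate}
If some polytope of type $(a,b)$ has two opposite mirrors, then there are infinitely many combinatorial types of polytopes of type $(a,b)$.
\end{corollary}
\begin{proof}
Let $(F,o)$ and $(F',o')$ be opposite mirrors of $P$, and double $P$ along $(F,o)$. The numbers $\varphi_F(o')$ and $\varphi_{F'}(o)$ are positive, so $F'$ and $\rho F'$ are facets of $\widehat P$, and $\rho o'$ represents a point of $\R^d$. These two facets are disjoint because they lie strictly on different sides of $F$. By \eqref{eq:rho}, $\varphi_G(\rho o')\geq0$ for $G\neq F,F'$, while
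\[
\varphi_{F'}(\rho o')=-1+2\varphi_{F'}(o)\varphi_F(o')\geq1.
\]
Hence $(F',o')$ satisfies (M1) in $\widehat P$. It also satisfies (M2), since the facets through a nonempty face of $F'$ are defined by the same functionals in $\widehat P$ as in $P$. By symmetry, $(\rho F',\rho o')$ is a mirror of $\widehat P$ as well. The two mirrors are opposite because $\varphi_{F'}(\rho o')^2\geq1$.

At least two facets $G$ of $P$ satisfy $\varphi_G(o)>0$, namely $F'$ and a facet given by (M2). Therefore $\widehat P$ has more facets than $P$, and we can repeat the construction indefinitely.
\end{proof}

\subsection{Doubling the polytope $1_{42}$}
Let $W$ be the Weyl group of type $E_8$, with roots of squared length $2$ and fundamental weights $\omega_1,\dots,\omega_8$. We label the diagram as in \cite[Plate VII]{Bourbaki}: the nodes $1,3,4,5,6,7,8$ form a path, and node $2$ is joined to node $4$. The weights generate an integral lattice, $-1\in W$, and
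\[
\langle\omega_1,\omega_1\rangle=4,\quad \langle\omega_8,\omega_8\rangle=2,\quad \langle\omega_1,\omega_8\rangle=2,\quad \langle\omega_1,\omega_2\rangle=5,\quad \langle\omega_8,\omega_2\rangle=3.
\]

The polytope $1_{42}$ is $\conv(W\omega_2)$. Its faces are given by Wythoff's construction \cite{Coxeter,Maxwell}, as follows. For a set $I$ of nodes, let $W_I$ be the corresponding parabolic subgroup, and let $I^\perp$ be the set of nodes that are neither in $I$ nor adjacent to it. The faces of dimension $k\geq1$ are the images under $W$ of the faces $F_I=\conv(W_I\omega_2)$, where $I$ is a connected set of $k$ nodes containing $2$. The faces containing $F_I$ are the faces $gF_{I'}$ with $I'\supseteq I$ and $g\in W_{I^\perp}$.

\begin{theorem}\label{thm:eight}
For all $2\leq i\leq d-2\leq6$, there are infinitely many combinatorial types of $(d-i)$-simplicial $i$-simple $d$-polytopes.
\end{theorem}
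\begin{proof}
By \cite[Theorem 5.1]{NZ}, this holds unless $(i,d)$ is $(3,8)$ or $(5,8)$. By duality and Corollary \ref{cor:iterate}, it is enough to check that $P=1_{42}$ has type $(3,5)$ and has two opposite mirrors.

The $3$-faces come from $I=\{2,4,3\}$ and $I=\{2,4,5\}$, and they are tetrahedra. The facets come from deleting node $1$ or node $8$. So $P$ is defined by
\[
\langle w,x\rangle\leq5\quad(w\in W\omega_1),\qquad \langle r,x\rangle\leq3\quad(r\in W\omega_8).
\]
Every $2$-face is equivalent under $W$ to $F_{\{2,4\}}$, and $\{2,4\}^\perp=\{1,6,7,8\}$. The facets through $F_{\{2,4\}}$ have as normals the two vectors of $W_{\{1\}}\omega_1$ and the four vectors of $W_{\{6,7,8\}}\omega_8$. Hence $P$ has type $(3,5)$. The groups $W_{\{1\}}$ and $W_{\{6,7,8\}}$ commute, the first fixes $\omega_8$, and the second fixes $\omega_1$. It follows that $\langle w,r\rangle=2$ whenever the facets with normals $w\in W\omega_1$ and $r\in W\omega_8$ share a $2$-face.

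Let $F$ be the facet with normal $\omega_1$, and let $o=\frac32\omega_1$. Then $\langle\omega_1,o\rangle=6>5$. By integrality and the Cauchy--Schwarz inequality, $\langle w,\omega_1\rangle\leq3$ for $w\in W\omega_1\setminus\{\omega_1\}$, and $\langle r,\omega_1\rangle\leq2$ for $r\in W\omega_8$. Thus $\langle w,o\rangle<5$ and $\langle r,o\rangle\leq3$, which proves (M1). Each $2$-face of $F$ lies in five facets other than $F$. Four of them have normals $r$ with $\langle r,o\rangle=3$, and the fifth has a normal $w$ with $\langle w,o\rangle<5$. This proves (M2).

So $(F,o)$ is a mirror, with $\varphi_F(x)=5-\langle\omega_1,x\rangle$. Since $P=-P$, the pair $(-F,-o)$ is also a mirror. The facets $F$ and $-F$ are disjoint, and $\varphi_F(-o)\varphi_{-F}(o)=11^2$.
\end{proof}

Unlike the families in \cite{NZ}, the two new families are not claimed to have a simplex facet and a simple vertex.

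\section{Minors}
\subsection{The definition and basic properties}
Let $P$ have type $(a,b)$. A \emph{central flag} of $P$ is a pair of faces $e=(\tau,\sigma)$ with $\tau\subset\sigma$, $\dim\tau=a-1$, and $\dim\sigma=a$. The $a$ vertices of $\tau$ are the \emph{rows} of $e$, and the $b$ facets containing $\sigma$ are its \emph{columns}. We denote the number of central flags by $c(P)$. Then
\begin{equation}\label{eq:c}
c(P)=(a+1)f_a(P)\geq c_{a,b}:=\frac{(a+b+1)!}{a!\,b!},
\end{equation}
with equality for the simplex.

\begin{definition}\label{def:minor}
Let $X$ be a set of $k$ rows of $e=(\tau,\sigma)$, and let $Y$ be a set of $l$ columns. Let $G=\tau\setminus X$, and let $H$ be the intersection of the columns not in $Y$ (so $H=P$ if there are none). We call $P[e;X,Y]:=H/G$ a \emph{$(k,l)$-minor} of $P$. Two minors are considered equal only if they come from the same pair $(G,H)$.
\end{definition}

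Here $\dim G=a-1-k$ and $\dim H=a+l$, and every pair $G\subset H$ of faces with these dimensions is a $(k,l)$-minor. The polytope $H/G$ has type $(k,l)$. Its central flags are the central flags of $P$ that lie in $[G,H]$, and its minors are minors of $P$. The rows and columns of $e$ in $H/G$ are identified with $X$ and $Y$. Deleting a column from $Y$ gives the corresponding facet of $H/G$, and deleting a row from $X$ gives the corresponding vertex figure.

A $(1,1)$-minor is a polygon. Its vertices and edges, which we call \emph{corners} and \emph{sides}, are $(a-1)$-faces and $a$-faces of $P$. We record the non-triangular polygons in a matrix.

\begin{definition}
For a row $x$ and a column $J$ of $e$, let $A_e(x,J)=0$ if $P[e;\{x\},\{J\}]$ is a triangle, and let $A_e(x,J)=1$ otherwise.
\end{definition}

Duality matches the central flags of $P$ with those of $P^*$. It exchanges rows with columns, dualizes minors, and transposes $A_e$.

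Assume that $a,b\geq1$, and fix $e=(\tau,\sigma)$. For $x\in\sigma$, let $F_x$ be the unique facet that contains $\sigma\setminus x$ but not $x$. For a column $J$, let $v_J$ be the vertex such that $\tau\cup v_J$ is the unique $a$-face through $\tau$ that is not contained in $J$.

\begin{lemma}\label{lm:matrix}\quad
\begin{enumerate}
\item $A_e(x,J)=0$ if and only if $v_J\in F_x$.
\item The minor $P[e;X,Y]$ is a simplex if and only if $A_e$ vanishes on $X\times Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
For part (1), write $P[e;\{x\},\{J\}]=H/G$. The sides at the corner $\tau$ are $\sigma$ and $\tau\cup v_J$, and they lead to the corners $\sigma\setminus x$ and $G\cup v_J$. The side at $\sigma\setminus x$ other than $\sigma$ is $H\cap F_x$. The polygon is a triangle exactly when this side contains $G\cup v_J$, that is, when $v_J\in F_x$.

Part (2) is clear if $X$ or $Y$ is empty. Otherwise, passing to the minor, we may assume that $P[e;X,Y]=P$. All minors of a simplex are simplices. Conversely, assume that $A_e=0$. Pair each $x\in\sigma$ with $F_x$, and pair each $v_J$ with $J$. This gives $a+b+1$ pairs consisting of a vertex and a facet that misses it. Each of these facets contains all the other listed vertices. Indeed, for the facets $F_x$ with $x\in\tau$ this follows from part (1), and for the remaining facets, which contain $\tau$, it follows from the definition of $v_J$. So in homogeneous coordinates, the listed vertices and the functionals of the listed facets are dual bases up to positive scalars. Hence every point of $P$ is a nonnegative combination of these vertices, and $P$ is a simplex.
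\end{proof}

\begin{corollary}\label{cor:basic}
Let $P$ be a polytope of type $(a,b)$ that is not a simplex.
\begin{enumerate}
\item For all $1\leq k\leq a$ and $1\leq l\leq b$, some $(k,l)$-minor of $P$ is not a simplex.
\item If $b\geq2$, then no $(a-1)$-face lies in two simplex facets. Dually, if $a\geq2$, then no $a$-face contains two simple vertices.
\end{enumerate}
\end{corollary}
\begin{proof}
For part (1), choose any $e$ and take $X\times Y$ to contain a nonzero entry of $A_e$. For part (2), suppose that an $(a-1)$-face $\tau$ lies in two simplex facets $F$ and $F'$. As $b\geq2$, some $a$-face $\sigma\supset\tau$ lies in both. The matrix $A_{(\tau,\sigma)}$ then vanishes outside the column $F$ and also outside the column $F'$. So it is zero, a contradiction.
\end{proof}

For simple polytopes, the first statement of part (2) appears in \cite[Section 2]{DFGLZ}.

\subsection{Simplex facets}
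If $F$ is a simplex facet of a non-simplex polytope and $\sigma\subseteq F$, then $F$ is the only nonzero column of $A_{(\tau,\sigma)}$. The next lemma shows that on average this column has many nonzero entries.

\begin{lemma}\label{lm:facet}
Let $2\leq k\leq l$, let $Q$ be a non-simplex polytope of type $(k,l)$, and let $F$ be a simplex facet of $Q$. Choose uniformly at random a central flag $e=(\tau,\sigma)$ with $\sigma\subseteq F$, and two distinct rows $x,x'$ of $e$. Then $A_e(x,F)=A_e(x',F)=1$ with probability at least $1/2$.
\end{lemma}
\begin{proof}
The facet $F$ has $k+l$ vertices, and $\tau$ is a uniformly random $k$-subset of $V(F)$. For $y\in V(F)$, let $F_y$ be the facet that meets $F$ in the ridge opposite to $y$. This agrees with our earlier notation when $y\in\sigma$. The facets through $\tau$ are $F$ and the $F_y$ with $y\notin\tau$. The intersection of the latter is an $k$-face $\tau\cup v(\tau)$, where $v(\tau)\notin F$. Set
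\[
S(\tau)=\{y\in V(F): v(\tau)\notin F_y\}\subseteq\tau,\qquad s=s(\tau)=|S(\tau)|.
\]
By Lemma \ref{lm:matrix}, $S(\tau)$ is the support of the column $F$ of $A_e$, and it is not empty. We must show that $\E[s(s-1)]\geq k(k-1)/2$.

Let $\mathcal S$ be the family of all the sets $S(\tau)$. If $S(\tau)\subseteq\tau'$, then $v(\tau)$ lies in $F_y$ for all $y\notin\tau'$. Hence $v(\tau)=v(\tau')$ and $S(\tau)=S(\tau')$. In other words, each $k$-subset of $V(F)$ contains exactly one member of $\mathcal S$. Consequently,
\begin{equation}\label{eq:union}
|S\cup S'|\geq k+1\quad\text{for distinct }S,S'\in\mathcal S.
\end{equation}

{\bf Claim 1}: \emph{$\E[s]\geq(k+1)/2$.} Let $S_0$ be a smallest member of $\mathcal S$. We may assume that $|S_0|<(k+1)/2$. If $\tau\supseteq S_0$, then $s=|S_0|$. As $S_0\neq\emptyset$, this happens with probability at most $k/(k+l)\leq1/2$. Otherwise $s\geq k+1-|S_0|$ by \eqref{eq:union}. The claim follows.

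{\bf Claim 2}: \emph{$\E[s(k-s)]\leq\frac{k-1}{l+1}\E[s]$.} We use the count behind Tits' inequality for Steiner systems \cite{Tits}. Call a $(k-1)$-subset $T$ of $V(F)$ \emph{free} if it contains no member of $\mathcal S$, and let $m$ be the number of free sets. For $y\in\tau$, we have $y\in S(\tau)$ if and only if $\tau\setminus y$ is free. Therefore $\sum_\tau s(\tau)=(l+1)m$.

Fix a free set $T$. The $l+1$ sets $S(T\cup y)$, for $y\in V(F)\setminus T$, are distinct, since each contains its own $y$. The sets $T\setminus S(T\cup y)$ are pairwise disjoint: if $z$ belonged to those for $y$ and $y'$, then $S(T\cup y)\cup S(T\cup y')$ would lie in the $k$-set $(T\setminus z)\cup\{y,y'\}$, contrary to \eqref{eq:union}. Hence $\sum_y\bigl(k-s(T\cup y)\bigr)\leq k-1$. Summing over all free sets gives $\sum_\tau s(\tau)(k-s(\tau))\leq(k-1)m$, as claimed.

Combining the two claims and using $l\geq k$, we obtain
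\[
\E[s(s-1)]=(k-1)\E[s]-\E[s(k-s)]\geq(k-1)\cdot\frac{l}{l+1}\cdot\frac{k+1}{2}\geq\frac{k(k-1)}{2}.\qedhere
\]
\end{proof}

\subsection{Random minors}
In this subsection, $P$ has type $(n,n)$ with $n\geq2$. A \emph{random $(k,l)$-minor} is $Q=P[e;X,Y]$, where the central flag $e$, the set $X$ of $k$ rows, and the set $Y$ of $l$ columns are chosen uniformly at random.

\begin{definition}
For $0\leq k,l\leq n$ and a random $(k,l)$-minor $Q$, let
\[
N_{k,l}=\Pr[\,Q\text{ is not a simplex}\,],\qquad D_{k,l}=\E\left[1-\frac{c_{k,l}}{c(Q)}\right],\qquad\delta=D_{1,1}.
\]
\end{definition}

By \eqref{eq:c}, we have
\begin{equation}\label{eq:DN}
0\leq D_{k,l}\leq N_{k,l},\qquad\text{and}\qquad D_{k,l}=N_{k,l}=0\ \text{ if }kl=0.
\end{equation}
A $p$-gon has $2p$ central flags. So $\delta=\E[1-3/p]$, where $p$ is the number of sides of a random $(1,1)$-minor. In particular, $N_{1,1}\leq4\delta$.

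\begin{remark}\label{rem:uniform}
Suppose that we also choose uniformly random subsets $X'\subseteq X$ and $Y'\subseteq Y$ of prescribed sizes, and let $Q'=P[e;X',Y']$. The triple $(Q,Q',e)$ determines all the choices. So it is uniformly distributed over the triples consisting of a minor $Q$ of $P$, a minor $Q'$ of $Q$, both of the prescribed types, and a central flag of $Q'$. Hence, given $Q$ and $Q'$, the flag $e$ is uniform among the central flags of $Q'$.
\end{remark}

Choose uniformly at random a central flag $e$, an ordered pair $(x,x')$ of distinct rows, and an ordered pair $(J,J')$ of distinct columns. Let $B$ be the resulting $2\times2$ submatrix of $A_e$, and put
\[
\alpha=\Pr\left[B=\begin{pmatrix}1&0\\1&0\end{pmatrix}\right],\qquad
\beta=\Pr\left[B=\begin{pmatrix}1&1\\0&0\end{pmatrix}\right].
\]

\begin{lemma}\label{lm:patterns}
We have $\Pr[A_e(x,J)=1,\ A_e(x,J')=0]\leq2\delta$ and $\alpha+\beta\leq2\delta$.
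\end{lemma}
\begin{proof}
Let $\Pi=P[e;\{x\},\{J\}]$, and let $p$ be its number of sides. In each part we condition on $\Pi$ and on a larger minor $Q$, and we show that the conditional probability is at most $2(1-3/p)$. By Remark \ref{rem:uniform}, $e$ is then uniform among the $2p$ central flags of $\Pi$. All the events require $A_e(x,J)=1$, so we may assume that $p\geq4$. In particular, $Q$ is not a simplex.

For the first inequality, take $Q=P[e;\{x\},\{J,J'\}]$. This is a simple $3$-polytope with $\Pi$ as a facet. We have $A_e(x,J')=0$ exactly when the other facet of $Q$ through the side of $e$ is a triangle. By Corollary \ref{cor:basic}(2), this cannot happen for two consecutive sides. So the probability is at most $1/2\leq2(1-3/p)$.

For the second inequality, take $Q=P[e;\{x,x'\},\{J,J'\}]$. This polytope has type $(2,2)$, and $\Pi=H/g$ for a facet $H$ and a vertex $g$ of $Q$. A side of $\Pi$ is a triangle of $Q$; mark it if the facet through it other than $H$ is a simplex. A corner of $\Pi$ is an edge of $Q$; mark it if its endpoint other than $g$ is a simple vertex. By Lemma \ref{lm:matrix}(2), the side of $e$ is marked if and only if the second column of $B$ is zero, and the corner of $e$ is marked if and only if the second row of $B$ is zero. Thus in both events, exactly one of the two elements of $e$ is marked.

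The corners and sides of $\Pi$ alternate around a cycle of length $2p$, whose edges are the central flags of $\Pi$. By Corollary \ref{cor:basic}(2), no two marked elements are at distance $2$ on this cycle. So each maximal run of marked elements is followed by at least two unmarked ones, and there are at most $\lfloor2p/3\rfloor$ runs. Each run accounts for two flags with exactly one marked element. For $p\geq4$ we have $2\lfloor2p/3\rfloor\leq4(p-3)$. Dividing by $2p$ gives the bound $2(1-3/p)$.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm:linear}
Let $P$ have type $(n,n)$ with $n\geq2$. Then
\[
N_{k,l}+N_{l,k}\leq4(k+l)\delta\qquad\text{for all }1\leq k,l\leq n.
\]
In particular, if $P$ is not a simplex, then $n\delta\geq1/4$.
\end{theorem}
\begin{proof}
The proof is by induction on $k+l$. The case $k=l=1$ is the inequality $N_{1,1}\leq4\delta$. By symmetry, assume that $k\leq l$ and $l\geq2$.

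Let $Q=P[e;X,Y]$ be a random $(k,l)$-minor, and choose an ordered pair $(J,J')$ of distinct elements of $Y$ uniformly at random. The facet $F=P[e;X,Y\setminus J]$ of $Q$ is a random $(k,l-1)$-minor. So $N_{k,l}-N_{k,l-1}$ is the probability of the event $\mathcal E$ that $F$ is a simplex and $Q$ is not. On this event, the column $J'$ vanishes on $X$ and the column $J$ does not.

If $k=1$, then $\Pr[\mathcal E]\leq2\delta$ by Lemma \ref{lm:patterns}. If $k\geq2$, choose also an ordered pair $(x,x')$ of distinct elements of $X$ uniformly at random. Condition on a pair $(Q,F)$ for which $\mathcal E$ holds. By Remark \ref{rem:uniform} and Lemma \ref{lm:facet}, $A_e(x,J)=A_e(x',J)=1$ with conditional probability at least $1/2$. Hence $\Pr[\mathcal E]\leq2\alpha$.

Passing to $P^*$ preserves $\delta$, replaces $N_{k,l}$ with $N_{l,k}$, and exchanges $\alpha$ with $\beta$. So $N_{l,k}-N_{l-1,k}$ is at most $2\delta$ if $k=1$, and at most $2\beta$ if $k\geq2$. In both cases, Lemma \ref{lm:patterns} yields
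\[
N_{k,l}+N_{l,k}\leq N_{k,l-1}+N_{l-1,k}+4\delta,
\]
which completes the induction. Finally, if $P$ is not a simplex, then $N_{n,n}=1$, and so $2\leq8n\delta$.
\end{proof}

\section{Applications: nonexistence}
\subsection{The sphere of minors}
We continue to assume that $P$ has type $(n,n)$ with $n\geq2$. To a minor $H/G$ we associate the set consisting of the vertices of $G$ and the facets of $P$ that contain $H$. For a $(k,l)$-minor, this set has $2n-k-l$ elements. Since $[\emptyset,G]$ and $[H,P]$ are Boolean, these sets form a simplicial complex $K$. The face poset of $K$ is the poset of intervals $[G,H]$ with $\dim G<n\leq\dim H$, ordered by reverse inclusion. By the result of \cite{BPSZ} quoted in Section 2, $K$ is a $(2n-1)$-sphere.

The facets of $K$ correspond to the central flags of $P$, so the $h$-numbers of $K$ add up to $c(P)$. As they are nonnegative, we may define a random variable $Z$ by
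\[
\Pr[Z=n-j]=h_j/c(P),\qquad0\leq j\leq2n.
\]
By the Dehn--Sommerville relations, $Z$ and $-Z$ have the same distribution.

For $q>1$, write $\lambda=q-1$ and $\xi=\lambda^2/q=q+q^{-1}-2$, and put
\[
t_j=t_j(q)=\binom nj\frac{\xi^j}{c_{j,j}},\qquad\Phi(q)=\sum_{j=1}^nt_j,
\]
\[
\Psi(q)=\frac{n\lambda}{q}\bigl(1+\Phi(q)\bigr)+\frac{q+1}{q}\sum_{j=1}^njt_j-2+\frac{2q}{(n+1)\lambda}.
\]
These quantities depend only on $n$ and $q$.

\begin{proposition}\label{prop:moments}
We have $\E[Z^2]=\frac n3(1-n\delta)$. Furthermore, for all $q>1$,
\[
\Phi(q)-2\delta\,\Psi(q)\ \leq\ \E[q^Z]-1\ \leq\ \Phi(q).
\]
\end{proposition}
\begin{proof}
Let $m_{k,l}=\binom nk\binom nl/c_{k,l}$. A $(k,l)$-minor $Q$ arises from exactly $c(Q)$ triples $(e,X,Y)$. So the number of $(k,l)$-minors is
\[
c(P)\binom nk\binom nl\,\E\left[\frac1{c(Q)}\right]=c(P)\,m_{k,l}(1-D_{k,l}).
\]
By \eqref{eq:h}, it follows that $q^n\,\E[q^Z]=\sum_{k,l\geq0}m_{k,l}(1-D_{k,l})\lambda^{k+l}$. Since $1/c_{k,l}=\int_0^1u^k(1-u)^l\,du$, we also have
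\begin{equation}\label{eq:simplex}
\begin{split}
\sum_{k,l\geq0}m_{k,l}\lambda^{k+l}&=\int_0^1(1+\lambda u)^n\bigl(1+\lambda(1-u)\bigr)^n\,du\\
&=q^n\int_0^1\bigl(1+\xi u(1-u)\bigr)^n\,du=q^n\bigl(1+\Phi(q)\bigr).
\end{split}
\end{equation}
Together with \eqref{eq:DN}, this gives
\begin{equation}\label{eq:mgf}
\E[q^Z]-1=\Phi(q)-q^{-n}\sum_{k,l\geq1}m_{k,l}D_{k,l}\lambda^{k+l}.
\end{equation}
As $\E[Z]=0$, comparing the coefficients of $\lambda^2$ shows that $\frac12\E[Z^2]=\frac n6-\frac{n^2}6\delta$. The upper bound on $\E[q^Z]$ follows from $D_{k,l}\geq0$.

For the lower bound, we use $m_{k,l}=m_{l,k}$, \eqref{eq:DN}, and Theorem \ref{thm:linear} to get
\[
\sum_{k,l\geq1}m_{k,l}D_{k,l}\lambda^{k+l}\leq2\delta\sum_{k,l\geq1}(k+l)m_{k,l}\lambda^{k+l}.
\]
It remains to show that the last sum is at most $q^n\Psi(q)$. Apply $\lambda\frac{d}{d\lambda}$ to \eqref{eq:simplex}. Since $\lambda\frac{d\xi}{d\lambda}=\frac{q+1}q\xi$, we obtain
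\[
\sum_{k,l\geq0}(k+l)m_{k,l}\lambda^{k+l}=q^n\left(\frac{n\lambda}q\bigl(1+\Phi(q)\bigr)+\frac{q+1}q\sum_{j=1}^njt_j\right).
\]
The terms with $kl=0$ contribute
\[
2\sum_{k=0}^n\binom nk\frac k{k+1}\lambda^k=2\left(q^n-\frac{q^{n+1}-1}{(n+1)\lambda}\right)\geq q^n\left(2-\frac{2q}{(n+1)\lambda}\right).
\]
Subtracting them completes the proof.
\end{proof}

\begin{example}
The hypersimplex with five tetrahedral and five octahedral facets has type $(2,2)$ and has $90$ central flags. Its $(1,1)$-minors are the vertex figures of its facets, namely $20$ triangles and $30$ quadrilaterals. Hence $\delta=1/6$. The sphere $K$ has $20$ vertices and $90$ facets, so its $h$-vector is $(1,16,56,16,1)$. This gives $\E[Z^2]=4/9=\frac23(1-2\delta)$, as Proposition \ref{prop:moments} predicts.
\end{example}

\subsection{Polytopes of type $(a,b)$ for large $a$ and $b$}
Proposition \ref{prop:moments} says that the variance of $Z$ is smaller than for the simplex by a factor of $1-n\delta$, while the exponential moments of $Z$ decrease only slightly. The following inequality lets us compare these two effects.

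\begin{lemma}\label{lm:cosh}
For all real $y$, we have $13y^2\geq28(\cosh y-1)-(\cosh2y-1)$.
\end{lemma}
\begin{proof}
Put $z=y^2$. The difference of the two sides equals
\[
13z+\sum_{j\geq1}\frac{4^j-28}{(2j)!}z^j\ \geq\ z\left(1-\frac z2+\frac{z^2}{20}+\frac{z^3}{180}\right),
\]
because $228/8!>1/180$ and all later coefficients are positive. Since $z(z-3)^2\geq0$, we have $z^3\geq6z^2-9z$. So the expression in parentheses is at least $1-\frac{11}{20}z+\frac1{12}z^2$. This quadratic has negative discriminant, and hence it is positive.
\end{proof}

\begin{theorem}\label{thm:main}
If $i\geq250$ and $d-i\geq250$, then every $(d-i)$-simplicial $i$-simple $d$-polytope is a simplex.
\end{theorem}
\begin{proof}
Let $n=250$. By Corollary \ref{cor:basic}(1), it suffices to show that every polytope $P$ of type $(n,n)$ is a simplex. By Theorem \ref{thm:linear}, this will follow if we prove that $n\delta<1/4$.

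Take $q=13/12$. The values of $\xi$ for $q$ and for $q^2$ are $1/156$ and $625/24336$, respectively. The numbers $t_j$ satisfy
\[
t_0=1,\qquad t_{j+1}=\frac{(n-j)\xi}{4j+6}\,t_j.
\]
To six decimal places, their first values are as follows.
\[
\begin{array}{c|cccccc}
j&1&2&3&4&5&6\\\hline
t_j(q)&0.267094&0.042632&0.004841&0.000426&0.000031&0.000002\\
t_j(q^2)&1.070088&0.684305&0.311318&0.109713&0.031507&0.007625
\end{array}
\]
In both rows, $t_{j+1}\leq t_j/4$ for $j\geq6$. So $\sum_{j>6}t_j\leq t_6/3$ and $\sum_{j>6}jt_j\leq3t_6$. Therefore
\[
0.315<\Phi(q)<0.316,\qquad\sum_{j=1}^njt_j(q)<0.37,\qquad\Phi(q^2)<2.22,
\]
and
\[
\Psi(q)<\frac{250}{13}\cdot1.316+\frac{25}{13}\cdot0.37-2+\frac{26}{251}<24.2.
\]

Let $\theta=\log q$, so that $\theta^2\leq2(\cosh\theta-1)=1/156$. By the symmetry of $Z$, we have $\E[\cosh\theta Z]=\E[q^Z]$ and $\E[\cosh2\theta Z]=\E[q^{2Z}]$. Apply Lemma \ref{lm:cosh} with $y=\theta Z$, take expectations, and use Proposition \ref{prop:moments}:
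\begin{align*}
\frac{125}{18}(1-n\delta)=\frac{13}{156}\,\E[Z^2]&\geq28\bigl(\E[q^Z]-1\bigr)-\bigl(\E[q^{2Z}]-1\bigr)\\
&\geq28\,\Phi(q)-56\,\delta\,\Psi(q)-\Phi(q^2)\\
&\geq6.6-5.4208\,n\delta.
\end{align*}
Since $6.944<125/18<6.945$, it follows that $1.52\,n\delta\leq0.345$. Hence $n\delta<0.23<1/4$.
\end{proof}

\begin{corollary}\label{cor:selfdual}
If $i\geq250$, then every self-dual $i$-simplicial $2i$-polytope is a simplex.
\end{corollary}
\begin{proof}
Such a polytope is also $i$-simple, so Theorem \ref{thm:main} applies.
\end{proof}

We end with two problems that our methods do not resolve. Non-simplex polytopes of type $(a,b)$ are known when $1\leq\min\{a,b\}\leq3$ and when $(a,b)=(4,4)$. By duality and Corollary \ref{cor:basic}(1), a negative answer to the first problem would show that this list is complete.

\begin{question}\quad
\begin{enumerate}
\item Is there a $4$-simplicial $5$-simple $9$-polytope other than the simplex?
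\item For $d\geq9$, is there a $3$-simplicial $(d-3)$-simple $d$-polytope that is combinatorially neither the simplex nor the demicube?
\end{enumerate}
\end{question}

\end{document}
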